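\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremmain}{Theorem \ref{main}}
\newtheorem*{propositionrigid}{Proposition \ref{rigid}}
\numberwithin{equation}{section}

\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\Ql{\overline{\mathbb{Q}}_\ell}
\def\Qb{\breve{\mathbb{Q}}_p}
\def\cD{\mathcal{D}}
\def\cR{\mathcal{R}}
\def\cB{\mathcal{B}}
\def\cM{\mathcal{M}}
\def\cO{\mathcal{O}}
\def\cA{\mathcal{A}}
\def\cL{\mathcal{L}}
\def\fa{\mathfrak{a}}
\def\bM{\mathbf{M}}
\def\one{\mathbf{1}}
\def\hG{\widehat{G}}
\def\GL{\mathrm{GL}}
\def\Hom{\mathrm{Hom}}
\def\uHom{\underline{\mathrm{Hom}}}
\def\RHom{\mathrm{RHom}}
\def\End{\mathrm{End}}
\def\Ext{\mathrm{Ext}}
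\def\tr{\mathrm{tr}}
\def\Bun{\mathrm{Bun}}
\def\Spd{\mathrm{Spd}}
\def\HK{\mathrm{HK}}
\def\dR{\mathrm{dR}}
\def\RigDA{\mathrm{RigDA}}

\title{Non-abelian Lubin--Tate theory:\\ The case $\ell=p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a finite extension of $\Q_p$. We compute the de Rham and Hyodo--Kato cohomology of the Drinfeld tower for $\GL_n(K)$, for every $n$, at every level and in every degree. It is isomorphic to the $\ell$-adic cohomology, compatibly with the actions of $\GL_n(K)$, of the division algebra and, in the Hyodo--Kato case, of the Weil group. In particular it realizes the Jacquet--Langlands and local Langlands correspondences. The same follows for the Lubin--Tate tower. The proof has two main steps: (1) a motivic complex over $\overline{\mathbb{F}}_p$ whose numerical realization has no self-extensions has isomorphic $\ell$-adic and crystalline realizations; and (2) Hecke operators on $\Bun_n$ split the motive of the tower into such complexes.
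\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The $\ell$-adic cohomology of the Drinfeld tower}
Let $K/\Q_p$ be finite, with uniformizer $\varpi$ and Weil group $W$, and let $C=\mathbb{C}_p$. Fix $n\geqslant 2$, and put $d=n-1$ and $G=\GL_n(K)$. Let $D$ be the division algebra of invariant $1/n$ over $K$. For $m\geqslant 1$, Drinfeld's symmetric space $\Omega\subset\mathbb{P}^d$ has a $G$-equivariant finite \'etale Galois covering $\cM_m$ with group
\[\Delta_m=D^\times/\varpi^{\Z}(1+\mathfrak{p}_D^m).\]
It is a smooth Stein space, defined over $K$ together with these actions. We always take its cohomology over $C$. For representations $H$ and $\rho$ of $\Delta_m$, write $H[\rho]=(H\otimes\rho)^{\Delta_m}$.

For $\ell\neq p$, the supercuspidal part of the $\ell$-adic cohomology was found by Harris \cite{Har} and Harris--Taylor \cite{HT}. The whole cohomology is given by Boyer's theorem \cite{Boy}, carried over from the Lubin--Tate tower by the isomorphism of Faltings and Fargues \cite{FGL}.

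\begin{theorem}[{see \cite[\S\S 2.1, 4.1]{Dat}}]\label{boyer}
Let $\rho$ be an irreducible $\Ql$-representation of $\Delta_m$. Write its Jacquet--Langlands transfer as a generalized Steinberg representation $\mathrm{St}_s(\tau)$, with $\tau$ supercuspidal. Then
\[H^{d+j}_c(\cM_m,\Ql)[\rho]\simeq\pi_j\otimes\sigma_j\qquad(0\leqslant j<s),\]
and the other degrees vanish. Here:
\begin{enumerate}
\item the $\pi_j$ are irreducible and pairwise non-isomorphic, $\pi_0$ is the discrete series attached to $\rho$, and $[\pi_j]=(-1)^j[\pi_0]$ modulo properly parabolically induced representations;
\item $\sigma_j=\sigma_0(-j)$, where $\sigma_0$ is an unramified twist of the irreducible smooth representation of $W$, of dimension $n/s$, attached to $\tau$.
\end{enumerate}
\end{theorem}

The word ``attached'' hides contragredients, which depend on the conventions for the actions and play no role below.

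\subsection{The work of Colmez, Dospinescu and Nizio\l}
The analogue of Theorem \ref{boyer} for $\ell=p$ concerns de Rham cohomology and its refinement, Hyodo--Kato cohomology. These are the groups which enter the $p$-adic local Langlands correspondence.

The de Rham cohomology of $\Omega$ itself is due to Schneider--Stuhler \cite{SS91}. For $n=2$, the whole tower was treated by Dospinescu--Le Bras \cite{DLB} (de Rham cohomology, $K=\Q_p$) and by Colmez--Dospinescu--Nizio\l\ \cite{CDN}. In higher dimension, Junger studied the tame coverings, and the introduction of \cite{Jun} records the problem for the full towers. Recently Dospinescu--Nizio\l\ \cite{DN} proved that the Drinfeld and Lubin--Tate towers have the same compactly supported de Rham and Hyodo--Kato cohomology, and deduced that it is admissible. Their paper also discusses related results of Dospinescu--Rodr\'iguez Camargo and of Su.

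As in \cite{Har,CDN}, uniformization gives access to the part of the cohomology which is supercuspidal for $G$. It does not show that nothing else occurs in the $\rho$-part, even when $s=1$. Trace formulas give only alternating sums, and do not exclude cancellation between degrees.

\subsection{The main theorem}
Write $L$ for the field $C$ when it serves as a field of coefficients, and fix an isomorphism $\iota:\Ql\simeq L$. Put
\[H^i_{c,\ell}(X)=H^i_c(X,\Ql)\otimes_\iota L,\qquad H^i_{c,p}(X)=H^i_{\HK,c}(X)\otimes_{\Qb}L\simeq H^i_{\dR,c}(X).\]
If $X$ is defined over $K$, then $W$ acts linearly on $H^i_{c,p}(X)$ by Fontaine's recipe.

\begin{theoremmain}
For all $K$, $n$, $m$ and $i$, there is an isomorphism
\[H^i_{c,p}(\cM_m)\simeq H^i_{c,\ell}(\cM_m)\]
of representations of $G\times D^\times\times W$. The monodromy operator on the left hand side is zero.
\end{theoremmain}

Thus Theorem \ref{boyer} holds for Hyodo--Kato cohomology, and
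\[H^{d+j}_{\dR,c}(\cM_m)[\rho]\simeq\pi_j^{\oplus n/s}\qquad(0\leqslant j<s),\]
with all other degrees vanishing. In particular the de Rham cohomology with compact support has finite length at each level. If $\rho$ corresponds to a supercuspidal representation, its $\rho$-part is supercuspidal and lies in the middle degree. Corollary \ref{cor} gives the analogous results for the Lubin--Tate tower and for compact quotients.

\subsection{Motivic complexes without self-extensions}
Let $\cD_k$ be the category of mixed motives over $k=\overline{\mathbb{F}}_p$ with coefficients in $L$, and let $R_\ell$ and $R_p$ be its $\ell$-adic and rigid realizations. It is not known in general that $R_\ell(A)$ and $R_p(A)$ have the same Betti numbers. There is however a third realization $\omega$, built from numerical equivalence, to which both degenerate. Writing $\cR(G)$ for the derived category of smooth representations, this gives:

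\begin{propositionrigid}
Let $A\in\cR(G)\otimes\cD_k$ be compact. If $\Ext^1_G(\omega A,\omega A)=0$, then $R_\ell A\simeq\omega A\simeq R_pA$ in $\cR(G)$.
\end{propositionrigid}

\subsection{Proof of the main theorem}
The motive of the tower is a Hecke transform of a representation of $D^\times$. We apply the Hecke operator to a projective generator $P$ of the block of $\rho$. The Langlands parameter of this block is multiplicity free, so the operator splits into $n$ invertible operators. Each summand of the motive therefore has the same endomorphisms as $P$, in the motivic sense, and Proposition \ref{rigid} applies. A central element then cuts out $\rho$, which settles the actions of $G$ and $D^\times$. We identify the action of $W$ by comparing slopes, and by comparing traces on a compact quotient.

\subsection{Connections}
We rely on Scholze's motivic version \cite{Sch25} of the work of Fargues--Scholze \cite{FS}, and on the motivic description of Hyodo--Kato cohomology by Binda--Gallauer--Vezzani \cite{BGV}. Scholze observes in \cite[Remark 2.1]{Sch25} that his independence of $\ell$ for $L$-parameters extends to $\ell=p$. Our concern is with the cohomology groups themselves.

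The splitting of Hecke operators into invertible pieces is familiar $\ell$-adically, see \cite{ALB,Ngu}. The view of numerical motives as a degeneration of homological ones appears in the work of Andr\'e--Kahn \cite{AK}. Proposition \ref{rigid} is a motivic form of the classical fact that a module without self-extensions is not a proper degeneration of another module.

\section{Notation}

Let $q$ be the cardinality of the residue field of $K$, and normalize the valuation $v$ of $L$ by $v(q)=1$. Let $I\subset W$ be the inertia subgroup. Fix a geometric Frobenius $\Phi\in W$, and let $\deg:W\to\Z$ send $\Phi$ to $1$.

Our categories are stable and $L$-linear, and tensor products of presentable categories are over $D(L)$ unless indicated. A \emph{tensor functor} is symmetric monoidal and preserves colimits. For a $p$-adic group $H$, we write $\cR(H)$ for the derived $\infty$-category of smooth $L[H]$-modules. A functor $F$ on motives induces $\mathrm{id}\otimes F$ on $\cR(G)$ tensored with motives, and we still call it $F$.

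Hyodo--Kato cohomology is the overconvergent one of \cite{CN}, over $\Qb$. If $X$ is smooth and Stein of dimension $d$, exhausted by dagger affinoids $X_a$, then Poincar\'e duality \cite{AGN} reads
\[H^i_{\HK,c}(X)=\varinjlim_a H^{2d-i}_{\HK}(X_a)^\vee(-d).\]
The same formula holds for de Rham and $\ell$-adic cohomology. If $X$ is defined over $K$ and $q=p^f$, then $w\in W$ acts linearly through $w\circ\varphi^{f\deg w}$.

\section{Motives and their realizations}

\subsection{Motives over $k$ and over $C$}
For a small v-stack $Y$ over $k$, let $\cD(Y)$ be the category of motivic sheaves of \cite{Sch24,Sch25}, with coefficients in $L$. Put $\cD_k=\cD(\ast)$ and $\cD_C=\cD(\Spd\, C)$.

The category $\cD_k$ is Voevodsky's category of motives over $k$, and $\RHom(\one,\one)=L$. It is generated by the Chow motives, which are compact and dualizable. They form the heart of a bounded weight structure on the compact objects \cite{Bon}. In particular $\Hom(M,N[i])=0$ for Chow motives $M,N$ and $i>0$.

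Pullback $\xi:\cD_k\to\cD_C$ identifies $\cD_C$ with the category of modules in $\cD_k$ over
\[\mathrm{Sym}(\one(-1)[-1])=\one\oplus\one(-1)[-1],\]
the second summand being the Kummer class of a pseudo-uniformizer \cite[\S 11]{Sch24}. The category $\RigDA(C)$ of rigid analytic motives has the same description \cite[\S 4]{BGV}. Hence the tensor functor $\RigDA(C)\to\cD_C$, sending a smooth rigid space to its motive, is an equivalence. Indeed, by tilting \cite{Vez} we may replace $C$ by $C^\flat$. There $\xi$ is base change on both sides, and the functor preserves the Kummer class.

As $k^\times\otimes\Q=0$, the algebra above has a unique augmentation up to homotopy. It defines the \emph{nearby motive} $\Psi:\cD_C\to\cD_k$, a tensor functor with $\Psi\xi\simeq\mathrm{id}$.

If $f:X\to\Spd\,C$ comes from a smooth partially proper rigid space of dimension $d$, with motive $M(X)$, we put $M_c(X)=f_!L=M(X)(-d)[-2d]$.

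\subsection{Realizations}
Let $R_\ell,R_p:\cD_k\to D(L)$ be the covariant $\ell$-adic and rigid realizations, with scalars extended to $L$. They are tensor functors. We use the following results of \cite[\S 4]{BGV}.
\begin{enumerate}
\item The functor $R_p\Psi$ is the Hyodo--Kato realization of $\RigDA(C)$, compatibly with $\varphi$. It is isomorphic to the overconvergent de Rham realization.
\item The functor $R_\ell\Psi$ is the $\ell$-adic realization of $\RigDA(C)$.
\end{enumerate}
For $N\in\cD_C$ and $?\in\{\ell,p\}$, write $H^i_?(N)=H^i(R_?\Psi N)$. Then $H^i_?(M_c(X))=H^i_{c,?}(X)$ for $X$ Stein or proper.

\subsection{The numerical realization}
Let $Y/k$ be smooth and projective. By Katz--Messing \cite{KM}, its K\"unneth projectors $p_b$ are polynomials in the Frobenius of a model of $Y$, and the same polynomials serve for $\ell$-adic and crystalline cohomology. By Jannsen \cite{Jan}, numerical motives form a semisimple graded category, which is Tannakian after the usual change of signs. This category is countably generated and $L$ is algebraically closed, so it has a fibre functor over $L$ \cite{Del}.

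We obtain a symmetric monoidal functor $M\mapsto(\omega^bM)_{b\in\Z}$ from Chow motives to graded vector spaces with the Koszul sign rule. Compose it with the weight complex functor, which is symmetric monoidal \cite{Aok}, take total complexes, and extend by colimits. The result is a tensor functor
\[\omega=\bigoplus_b\omega^b[-b]:\cD_k\to D(L),\]
where each $\omega^b$ is exact and takes Chow motives to degree $0$.

Tensor functors preserve the categorical trace $\mathrm{Tr}$. So, for an endomorphism $h$ of a Chow motive $M$ and $?\in\{\ell,p\}$,
\begin{equation}\label{traces}
\tr(h\mid H^bR_?M)=(-1)^b\,\mathrm{Tr}(hp_b)=\tr(h\mid\omega^bM).
\end{equation}

\begin{proposition}\label{rigid}
Let $A\in\cR(G)\otimes\cD_k$ be compact. If $\Ext^1_G(\omega A,\omega A)=0$, then $R_\ell A\simeq\omega A\simeq R_pA$ in $\cR(G)$.
\end{proposition}

\begin{proof}
As $A$ is compact, it lies in $\cR(G)\otimes\langle M\rangle$, where $\langle M\rangle\subset\cD_k$ is the localizing subcategory generated by a single Chow motive $M$. The dg algebra $E=\RHom(M,M)$ has no cohomology in positive degrees. Evaluation at $M$ identifies $L$-linear colimit-preserving functors $\langle M\rangle\to D(L)$ with left $E$-modules.

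The module $\omega M$ is the sum of the shifted $H^0(E)$-modules $\omega^bM[-b]$. These are semisimple, because $H^0(E)$ acts on them through the semisimple algebra of numerical endomorphisms. By \eqref{traces} and Lemma \ref{filtration}, the restriction of $R_?$ to $\langle M\rangle$ has a finite filtration by functors whose graded pieces add up to $\omega$.

Hence $R_?A$ has a finite filtration in $\cR(G)$ whose graded pieces add up to $\omega A$. We conclude by Lemma \ref{split}.
\end{proof}

To check the hypothesis we use the enriched Hom. In a presentable $\cD_k$-linear category, $\uHom(A,B)\in\cD_k$ represents the functor $N\mapsto\Hom(N\otimes A,B)$. For $A,B\in\cR(G)\otimes\cD_k$ with $A$ compact, the natural map
\begin{equation}\label{enriched}
\omega\,\uHom(A,B)\to\RHom_G(\omega A,\omega B)
\end{equation}
is an isomorphism. Indeed, it suffices to take $A=\mathrm{ind}_U^G(L)\otimes M$, with $U$ compact open and $M$ a Chow motive. Both sides are then $\omega(B^U\otimes M^\vee)$.

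\subsection{Slopes}\label{slopesection}
We grade the functors $H^i_?$ on $\cD_C$ by rational numbers, called \emph{slopes}. It suffices to do so naturally on compact motives $N$ with rational coefficients.

For $?=p$ we use the Dieudonn\'e--Manin decomposition for $\varphi$. For $?=\ell$ we use that the compact objects of $\RigDA(C)$ form the colimit of those of $\RigDA(K')$, for $K'/K$ finite \cite{BGV}. So all sufficiently divisible powers $\Phi^a$ act on $H^i_\ell(N)$. We let $H^i_\ell(N)^\lambda$ be the sum of the generalized eigenspaces of $\Phi^a$ for the eigenvalues of valuation $a\lambda$.

If $X$ is defined over $K$, then in both theories $H^i_{c,?}(X)^\lambda$ is the part on which the eigenvalues of $\Phi$ have valuation $\lambda$. For $?=p$, the reason is that the Hyodo--Kato cohomology of a dagger affinoid over $K$ descends to a finite unramified extension of $\Q_p$, over which a power of $\Phi$ acts as a power of $\varphi$.

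\begin{proposition}\label{slopes}
Let $N\in\cD_C$ be compact, $h\in\End(N)$ and $\lambda\in\Q$. Then $\sum_i(-1)^i\tr(h\mid H^i_?(N)^\lambda)$ is the same for $?=\ell$ and $?=p$.
\end{proposition}

\begin{proof}
For Chow motives $M$ and $M'$ we have
\[\Hom(\xi M,\xi M'[i])=\Hom(M,M'[i])\oplus\Hom(M,M'(-1)[i-1]).\]
The last term vanishes for $i\geqslant0$, because $M'(-1)[-2]$ is a Chow motive. Hence the compact objects of $\cD_C$ have a bounded weight structure, and $\xi$ identifies its heart with the Chow motives over $k$.

Every endomorphism extends to a weight truncation triangle \cite{Bon}, and both alternating sums are additive in such triangles. We may therefore suppose that $N=\xi M$ and that $h$ is an endomorphism of the Chow motive $M$.

Choose a model of $(M,h)$ over a finite field, with Frobenius endomorphism $F$. In both theories the slopes are read off from the valuations of the eigenvalues of $F$, by the same rule. So there is one polynomial $Q\in L[Y]$ such that $Q(F)$ is the projector onto slope $\lambda$ in both. The two sums then equal $\mathrm{Tr}(hQ(F))$.
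\end{proof}

\section{Hecke operators and the motive of the tower}

\subsection{The motivic Hecke action}
Let $\Bun_n$ be the stack of rank $n$ bundles on the Fargues--Fontaine curve of $K$. Put $\cB=\cD(\Bun_n)$ and $\hG=\GL_{n,L}$. We write $j_G$ and $j_D$ for the open immersions of the strata of $\cO^n$ and $\cO(1/n)$. Their automorphism groups are $G$ and $D^\times$.

\begin{theorem}[{\cite[Theorem 3.1 and \S\S 4--6]{Sch25}}]\label{scholze}\leavevmode
\begin{enumerate}
\item The category $\cB$ is $\cD_k$-linear and compactly generated. The sheaves on the two strata form $\cR(G)\otimes\cD_k$ and $\cR(D^\times)\otimes\cD_k$. Extension by zero is fully faithful, and both it and restriction preserve compact objects. An object of $\cB$ is suave if and only if, on each stratum, its invariants under open pro-$p$ subgroups are compact in $\cD_k$.
\item Functorially in finite sets $J$, there is an exact monoidal functor $Z\mapsto T_Z$ from $\mathrm{Rep}(\hG^J)$ to the $W^J$-equivariant, $\cD_k$-linear, colimit-preserving endofunctors of $\cB$. For one leg, the geometric Hecke transform of $A\in\cB$ over $\Spd\,C$ lies in $\cB\otimes_{\cD_k}\cD_C$, and $T_ZA$ is its image under $\Psi$.
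\item The resulting excursion operators act on irreducible smooth representations by the same scalars as the $\ell$-adic excursion operators of \cite{FS}.
\end{enumerate}
\end{theorem}

In \cite{Sch25} the equivariance is under a Weil--Deligne group, which rationally is $\mathbb{G}_a\rtimes W$. We have restricted it to $W$, and forgetting the monodromy is the functor $\Psi$.

Let $V$ be the standard representation of $\hG$ or its dual, chosen so that $T_V$ lowers the degree of bundles by one. For $\GL_n$, half Tate twists can be avoided by a twist depending on the degree. We normalize in this way, so that the kernel of $T_V$ is the constant sheaf $L[d]$. This changes all parameters in (3) by one fixed unramified character.

Let $S\subset W$ be a finite subset. Put $\cO_S=\cO(\hG^S)$ and $\cA=\cO_S^{\hG}$, and let $X_\gamma\in\End(V)\otimes\cO_S$ be the universal matrix at $\gamma\in S$. Apply the universal property \cite[Theorem X.1.1]{FS} to the free group on $S$. It extends (2) to an action of $\mathrm{Perf}(\hG^S/\hG)$ on $\cB$ by $\cD_k$-linear functors. The bundle $Z\otimes\cO_S$ acts by $T_Z$, and the endomorphisms $\cA$ of the unit act by the excursion operators. As $\mathrm{Perf}(\hG^S/\hG)$ is symmetric monoidal, $T_Z$ commutes with the action of $\cA$.

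\subsection{The motive of the tower}

\begin{lemma}\label{tower}\leavevmode
\begin{enumerate}
\item For $\tau\in\cR(D^\times)$ we have $T_Vj_{D!}\tau=j_{G!}A(\tau)$, with $A(\tau)\in\cR(G)\otimes\cD_k$. If $\tau$ is compact, so is $A(\tau)$.
\item Let $\rho$ be an irreducible representation of $\Delta_m$. Then $A(\rho)=\Psi\bM_\rho[d]$, where $\bM_\rho\in\cR(G)\otimes\cD_C$ is the motive $(M_c(\cM_m)\otimes\rho)^{\Delta_m}$ with its natural action of $G$.
\item For every open pro-$p$ subgroup $U\subset G$, the motive $\bM_\rho^U$ is compact.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\mathcal{E}\subset\cO(1/n)$ be a modification of colength one. A subbundle of $\mathcal{E}$ of positive degree would have rank less than $n$, hence slope greater than $1/n$. This is impossible, so $\mathcal{E}$ is trivial. By base change, $T_Vj_{D!}\tau$ is supported on the stratum of $\cO^n$. The functor $T_V$ preserves compact objects, since its right adjoint $T_{V^\vee}$ preserves colimits.

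(2) Over $\Spd\,C$, the fibre of the Hecke correspondence above $\cO^n$ is $\mathbb{P}^d$. The locus where the modified bundle is isomorphic to $\cO(1/n)$ is $\Omega$. The $D^\times$-torsor of such isomorphisms is the Drinfeld tower at infinite level \cite[\S 24.3]{SW}, and we normalize the group actions by this description. So the stalk of the geometric Hecke transform is $f_!\cL_\rho[d]$, where $f:\Omega\to\Spd\,C$ and $\cL_\rho$ is the local system attached to $\rho$. As $\cM_m\to\Omega$ is a finite \'etale $\Delta_m$-torsor, $f_!\cL_\rho=(M_c(\cM_m)\otimes\rho)^{\Delta_m}$.

(3) The sheaf $j_{D!}\rho$ is suave by Theorem \ref{scholze}(1). Over $\Spd\,C$, both projections of the Hecke correspondence are $\mathbb{P}^d$-bundles. Suaveness is preserved by base change, smooth pullback and proper pushforward \cite[\S 4]{HM}. So $\bM_\rho$ is suave over $\Spd\,C$, and $\bM_\rho^U$ is dualizable. The unit of $\cD_C$ is compact, so $\bM_\rho^U$ is compact.
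\end{proof}

In particular, $H^i_?(\bM_\rho)=H^i_{c,?}(\cM_m)[\rho]$ as representations of $G$.

\subsection{Excursion operators on a projective generator}
Fix an irreducible representation $\rho$ of $\Delta_m$. Let $\phi$ be the representation of $W$ on $V$ given by its Fargues--Scholze parameter. By \cite[Theorem 1.0.3]{HKW}, this parameter is the semisimplification of the usual one. Hence
\[\phi=\bigoplus_{j=0}^{s-1}\sigma\otimes|\cdot|^j,\]
with $\sigma$ smooth and irreducible. For $t\in L^\times$, let $\rho_t$ be the unramified twist of $\rho$ with parameter $\phi_t=\phi\otimes t^{\deg}$. Let $\kappa$ be the number of unramified characters which fix $\rho$. The Jacquet--Langlands and local Langlands correspondences commute with twists, so $\kappa$ is also the number of unramified characters which fix $\sigma$.

Let $\rho_0$ be an irreducible constituent of $\rho|_{\cO_D^\times}$, and put $P=\mathrm{ind}_{\cO_D^\times}^{D^\times}\rho_0$. This representation is finitely generated and projective. The stabilizer of $\rho_0$ has index $\kappa$ in $D^\times$, and $\rho_0$ extends to it. By Clifford theory $\End(P)=L[u^{\pm1}]$, the module $P$ is free over this ring, and we can choose $u$ so that
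\[P/(u-t^\kappa)P\simeq\rho_t\qquad(t\in L^\times).\]

For any $S$, the action of $\cA$ on $j_{D!}P$ is a homomorphism $\theta:\cA\to L[u^{\pm1}]$. As in \cite[\S 8]{DHKM}, we read it off from the family of unramified twists. Theorem \ref{scholze}(3) gives
\begin{equation}\label{theta}
\theta(a)|_{u=t^\kappa}=a\big((\phi_t(\gamma))_{\gamma\in S}\big)\qquad(t\in L^\times).
\end{equation}
Put $\fa=\ker\theta$.

\begin{lemma}\label{regular}
We can choose $S$ so that $\theta$ is surjective, and so that some $x\in(\End(V)\otimes\cO_S)^{\hG}$ has characteristic polynomial congruent to $\prod_{i=1}^n(Y-i)$ modulo $\fa$.
\end{lemma}

\begin{proof}
Put $W'=\deg^{-1}(\kappa\Z)$. By Clifford theory $\sigma|_{W'}=\sigma^{(1)}\oplus\cdots\oplus\sigma^{(\kappa)}$, where the $\sigma^{(a)}$ are irreducible and pairwise non-isomorphic on $I$. For fixed $a$, the twists $\sigma^{(a)}\otimes|\cdot|^j$ have distinct determinants. So $\phi|_{W'}$ is semisimple and multiplicity free. By the density theorem, there is $x_0=\sum c_\gamma\gamma\in L[W']$ such that $\phi(x_0)$ has eigenvalues $1,\dots,n$.

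The span of $\sigma(I)$ is $\prod_a\End(\sigma^{(a)})$, which contains $\sigma(W')$. Hence $\tr\,\sigma$ does not vanish identically on any coset of $I$ in $W'$. Moreover $\tr\,\phi(\gamma)=\tr\,\sigma(\gamma)\sum_j|\gamma|^j$, and the last factor is a positive rational number. So there are $\gamma^\pm\in W$ of degree $\pm\kappa$ with $\tr\,\phi(\gamma^\pm)\neq0$.

Let $S$ consist of $\gamma^+$, $\gamma^-$ and the support of $x_0$. By \eqref{theta}, $\theta(\tr\,X_{\gamma^\pm})$ is a non-zero multiple of $u^{\pm1}$, so $\theta$ is surjective. Choose $a_\gamma\in\cA$ with $\theta(a_\gamma)=u^{-\deg(\gamma)/\kappa}$, and put $x=\sum c_\gamma a_\gamma X_\gamma$. For every $t$, the value of $x$ at $(\phi_t(\gamma))_{\gamma\in S}$ is $\phi(x_0)$. The coefficients of the characteristic polynomial of $x$ lie in $\cA$, and \eqref{theta} gives the congruence.
\end{proof}

We fix such a set $S$ from now on.

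\subsection{Splitting the Hecke operator}

\begin{proposition}\label{splitting}
There is a decomposition $A(P)=A_1\oplus\cdots\oplus A_n$ in $\cR(G)\otimes\cD_k$ such that
\[\uHom(A_i,A_i)\simeq\End(P)\otimes\one\qquad(1\leqslant i\leqslant n).\]
\end{proposition}

\begin{proof}
Let $\cB_\fa$ be the full subcategory of the homotopy category of $\cB$ formed by the objects killed by $\fa$. It contains $j_{D!}P$. It is stable under direct summands, under the functors $T_Z$, and under $N\otimes-$ for $N\in\cD_k$.

Put $\overline{\cO}=\cO_S/\fa\cO_S$. As $\hG$ is linearly reductive, for representations $Z,Z'$ of $\hG$ we have
\[(\Hom(Z,Z')\otimes\overline{\cO})^{\hG}=(\Hom(Z,Z')\otimes\cO_S)^{\hG}\otimes_{\cA}\cA/\fa.\]
So the monoidal category of equivariant modules $Z\otimes\overline{\cO}$ acts on $\cB_\fa$. Idempotents split in $\cB_\fa$, so the action extends to the direct summands of these modules. We denote it by $*$. It commutes with $N\otimes-$, naturally in $N$.

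By Lemma \ref{regular} and the Cayley--Hamilton theorem, $x$ satisfies $\prod_i(x-i)=0$ on $V\otimes\overline{\cO}$. Its eigenspaces give an equivariant decomposition
\[V\otimes\overline{\cO}=\cL_1\oplus\cdots\oplus\cL_n.\]
The characteristic polynomial has simple roots, so each $\cL_i$ is projective of rank one. It is therefore invertible, and its inverse is a summand of $V^\vee\otimes\overline{\cO}$. Thus $\cL_i*-$ is an autoequivalence of $\cB_\fa$.

Now $j_{G!}A(P)=\bigoplus_i\cL_i*j_{D!}P$, so $\cL_i*j_{D!}P=j_{G!}A_i$ for a summand $A_i$ of $A(P)$. Naturally in $N\in\cD_k$, we have
\[\Hom(N\otimes A_i,A_i)\simeq\Hom\big(\cL_i*(N\otimes j_{D!}P),\,\cL_i*j_{D!}P\big)\simeq\Hom(N\otimes P,P).\]
By Yoneda's lemma, $\uHom(A_i,A_i)\simeq\uHom(P,P)$. This is $\End(P)\otimes\one$, because $P$ is finitely generated and projective.
\end{proof}

\begin{corollary}\label{Gaction}
We have $R_pA(\rho)\simeq R_\ell A(\rho)$ in $\cR(G)$. In particular, $H^i_{c,p}(\cM_m)[\rho]\simeq H^i_{c,\ell}(\cM_m)[\rho]$ as representations of $G$, for all $i$.
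\end{corollary}

\begin{proof}
Each $A_i$ is compact, by Lemma \ref{tower}(1). By \eqref{enriched} and Proposition \ref{splitting}, the complex $\RHom_G(\omega A_i,\omega A_i)$ is concentrated in degree $0$. Proposition \ref{rigid} gives $R_pA_i\simeq R_\ell A_i$, and hence $R_pA(P)\simeq R_\ell A(P)$.

Choose $z\in\cA$ with $\theta(z)=u-1$. Then $\rho$ is the cone of $z$ on $P$. As $T_V$ commutes with $z$, the object $A(\rho)$ is the cone of $z$ on $A(P)$.

Through $j_{G!}$, the element $z$ defines a $\cD_k$-linear endomorphism of the identity functor of $\cR(G)\otimes\cD_k$. Equivalently, it defines an endomorphism of the functor $\cR(G)\to\cR(G)\otimes\cD_k$. This functor is fully faithful, since $\RHom(\one,\one)=L$. So $z=z_0\otimes\mathrm{id}$ for an endomorphism $z_0$ of the identity functor of $\cR(G)$.

Thus $R_?A(\rho)$ is the cone of $z_0$ on $R_?A(P)$, with the same $z_0$ for both realizations. Every isomorphism in $\cR(G)$ commutes with $z_0$, so the two cones are isomorphic. The last assertion follows from Lemma \ref{tower}(2).
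\end{proof}

\section{Compact quotients}

Let $\Gamma\subset\mathrm{SL}_n(K)$ be a torsion-free cocompact lattice; such lattices exist by \cite{BH}. Then $\Gamma\backslash\Omega$ is a smooth projective variety over $K$ \cite{Mus}. So is its finite \'etale covering $X_\Gamma=\Gamma\backslash\cM_m$.

The group $\Gamma$ acts freely on the building. Hence $\Gamma\backslash\Omega$ has a finite covering by affinoids, defined over $K$, above which $\Omega\to\Gamma\backslash\Omega$ is trivial. Mayer--Vietoris for its pullback to $X_\Gamma$ gives, for $?\in\{\ell,p\}$, a spectral sequence of representations of $\Delta_m\times W$:
\begin{equation}\label{CL}
H_a(\Gamma,H^b_{c,?}(\cM_m))\Longrightarrow H^{b-a}_{c,?}(X_\Gamma).
\end{equation}

Let $\pi$ be a finite length representation of $G/\varpi^\Z$. The Schneider--Stuhler resolution shows that $H_*(\Gamma,\pi)$ is finite dimensional. It also shows that its Euler characteristic $\chi(\Gamma,\pi)$ is the covolume of $\Gamma$ times the value at $1$ of the Euler--Poincar\'e function of $\pi$. This value is zero for properly induced representations, and is the formal degree for discrete series \cite[III.4]{SS97}. By Theorem \ref{boyer}(1),
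\begin{equation}\label{euler}
\chi(\Gamma,\pi_j)=(-1)^j\chi(\Gamma,\pi_0)\neq0.
\end{equation}

\begin{lemma}\label{ochiai}
In the Grothendieck group of representations of $\Delta_m\times W$,
\[\sum_i(-1)^i[H^i_{c,p}(X_\Gamma)]=\sum_i(-1)^i[H^i_{c,\ell}(X_\Gamma)].\]
\end{lemma}

\begin{proof}
Let $X$ be a smooth proper variety over a $p$-adic field. Its Hyodo--Kato cohomology is $D_{\mathrm{pst}}$ of its $p$-adic \'etale cohomology \cite{CN}. Ochiai's theorem \cite[Theorem D]{Och} says that each Weil group element of non-negative degree has the same alternating trace on it as on the $\ell$-adic cohomology of $X$.

Let $\delta\in\Delta_m$, and let $w\in W$ have degree $a>0$. Let $K_a/K$ be the unramified extension of degree $a$. Twist $X_\Gamma$ over $K_a$ by the unramified homomorphism from the Galois group of $K_a$ to $\langle\delta\rangle$ which sends $w$ to $\delta$. In both theories, $w$ acts on the cohomology of the twist as $(\delta,w)$ acts on that of $X_\Gamma$. So $(\delta,w)$ has the same trace on the two virtual representations.

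For arbitrary $w$, the trace of $(\delta,w\Phi^a)$ satisfies a linear recurrence in $a\in\Z$ with non-zero roots. It is therefore determined by its values for large $a$. Thus all traces agree.
\end{proof}

\section{The cohomology of the Drinfeld tower}

\begin{theorem}\label{main}
For all $K$, $n$, $m$ and $i$, there is an isomorphism
\[H^i_{c,p}(\cM_m)\simeq H^i_{c,\ell}(\cM_m)\]
of representations of $G\times D^\times\times W$. The monodromy operator on the left hand side is zero.
\end{theorem}

\begin{proof}
The group $D^\times$ acts through the finite group $\Delta_m$, so it suffices to treat the $\rho$-part for each irreducible $\rho$. We use the notation of Theorem \ref{boyer}, transported by $\iota$.

\medskip
\emph{We first determine the action of $G$.} By Corollary \ref{Gaction}, $H^i_{c,p}(\cM_m)[\rho]$ vanishes unless $i=d+j$ with $0\leqslant j<s$. In that case it is a sum of $n/s$ copies of $\pi_j$. The actions of $G$ and $W$ commute, so Schur's lemma gives
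\[H^{d+j}_{c,p}(\cM_m)[\rho]=\pi_j\otimes\sigma'_j\]
for a representation $\sigma'_j$ of $W$ of dimension $n/s$.

\medskip
\emph{We next compare slopes.} A power of $\Phi$ acts on the smooth irreducible representation $\sigma_0$ by a scalar. So $\sigma_0$ has a single slope $\lambda_0$, and $\sigma_j=\sigma_0(-j)$ has the single slope $\lambda_0+j$.

Let $U\subset G$ be an open pro-$p$ subgroup, and let $h$ lie in the Hecke algebra of $(G,U)$. By Lemma \ref{tower}(3), Proposition \ref{slopes} applies to the endomorphism $h$ of $\bM_\rho^U$. For every $\lambda$ it gives
\[\sum_j(-1)^j\,\tr(h\mid\pi_j^U)\,\big(\dim(\sigma'_j)^\lambda-\dim\sigma_j^\lambda\big)=0.\]
The $\pi_j$ are pairwise non-isomorphic, so their characters are linearly independent. Hence $\sigma'_j$ also has the single slope $\lambda_0+j$. The monodromy operator commutes with $G\times D^\times$ and lowers slopes by one, so it is zero.

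\medskip
\emph{We finally identify $\sigma'_j$.} Take Euler characteristics in the $\rho$-part of \eqref{CL}. With Lemma \ref{ochiai}, this gives
\[\sum_j(-1)^j\chi(\Gamma,\pi_j)\big([\sigma'_j]-[\sigma_j]\big)=0\]
in the Grothendieck group of $W$. By \eqref{euler}, $\sum_j[\sigma'_j]=\sum_j[\sigma_j]$. Keeping the constituents of slope $\lambda_0+j$, we find $[\sigma'_j]=[\sigma_j]$. As $\sigma_j$ is irreducible, $\sigma'_j\simeq\sigma_j$.
\end{proof}

\begin{corollary}\label{cor}\leavevmode
\begin{enumerate}
\item The compactly supported Hyodo--Kato and $\ell$-adic cohomology groups of the Lubin--Tate tower modulo $\varpi^\Z$, taken in the colimit over all levels, are isomorphic in each degree as representations of $G\times D^\times\times W$.
\item For every torsion-free cocompact lattice $\Gamma\subset\mathrm{SL}_n(K)$ and every $i$, the representations $H^i_{c,p}(X_\Gamma)$ and $H^i_{c,\ell}(X_\Gamma)$ of $\Delta_m\times W$ have the same semisimplification.
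\end{enumerate}
\end{corollary}

\begin{proof}
(1) The two towers have the same compactly supported cohomology, by \cite{FGL} in the $\ell$-adic case and by \cite[Theorem 1.1]{DN} in the Hyodo--Kato case. For the Drinfeld tower, the colimit over $m$ is the direct sum of its $D^\times$-isotypic parts, and each of these occurs at finite level. So Theorem \ref{main} applies.

(2) By Theorem \ref{main}, the two spectral sequences \eqref{CL} have isomorphic second pages. On the $\rho$-part, distinct rows have distinct slopes, so all differentials vanish.
\end{proof}

\appendix
\section{Two lemmas on filtrations}

\begin{lemma}\label{filtration}
Let $E$ be a dg $L$-algebra with $H^i(E)=0$ for $i>0$. Let $X$ and $Y$ be left $E$-modules with finite dimensional total cohomology. Suppose that $Y$ is a direct sum of shifts of semisimple $H^0(E)$-modules. Suppose also that, for every $b$, each element of $H^0(E)$ has the same trace on $H^b(X)$ and on $H^b(Y)$. Then $X$ has a finite filtration whose graded pieces have direct sum isomorphic to $Y$.
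\end{lemma}

\begin{proof}
The derived category of $E$-modules has a $t$-structure whose heart is the category of $H^0(E)$-modules. The truncations filter $X$, with graded pieces $H^b(X)[-b]$. Refine this filtration by a composition series of each $H^b(X)$. As $L$ has characteristic zero, the equality of traces shows that the composition factors of $H^b(X)$ add up to $H^b(Y)$.
\end{proof}

\begin{lemma}\label{split}
Let $X$ be an object of a stable category, with a finite filtration with graded pieces $B_1,\dots,B_r$. Put $B=\bigoplus_aB_a$. If $\Hom(B,B[1])=0$, then $X\simeq B$.
\end{lemma}

\begin{proof}
By induction on $r$, there is an exact triangle $B_1\oplus\cdots\oplus B_{r-1}\to X\to B_r$. Its connecting map lies in a direct summand of $\Hom(B,B[1])$, so it is zero.
\end{proof}

\end{document}
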